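\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathptmx}
\usepackage{mathtools}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\ra}{\rightarrow}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\DeclareMathOperator{\Int}{Int}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{ques}{Question}

\begin{document}

\title{Raising Dimension With Nothing But Absolute Retracts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Borsuk asked whether an upper semicontinuous decomposition of a compact ANR into absolute retracts always has an ANR as its quotient. In 1981 van Mill found a counterexample on the Hilbert cube. That left the question for finite-dimensional spaces, where it amounts to asking whether such a decomposition can raise dimension. In this paper we show that it can. Every compactum of finite integral cohomological dimension is the image of a finite-dimensional compactum under a map whose point inverses are all absolute retracts. As a consequence, the $27$-dimensional cube has an upper semicontinuous decomposition into compact absolute retracts whose quotient is infinite-dimensional and is not an ANR.
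\end{abstract}

\maketitle

\section{Introduction}

A compact absolute retract (AR) has the homotopy properties of a point, both globally and locally. One therefore expects that little harm can come from collapsing a family of disjoint ARs to points. Call a continuous surjection of compacta (compact metric spaces) an \emph{AR-map} if every point inverse is an AR. In 1957, Smale \cite{smale} proved a Vietoris theorem which shows that the image of a compact absolute neighborhood retract (ANR) under an AR-map is locally $k$-connected for every $k$. So the image is an ANR whenever it is finite-dimensional. Borsuk \cite{borsuk} asked whether it is always an ANR. When the domain is a cube, a compact manifold, or any other finite-dimensional compact ANR, the image is an ANR exactly when it is finite-dimensional, and Borsuk's question becomes the following one.
\begin{quote}
Can an AR-map carry a finite-dimensional compactum onto an infinite-dimensional one?
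\end{quote}

We show that the answer is yes. In fact, the images of finite-dimensional compacta under AR-maps are exactly the compacta whose integral cohomological dimension $\dim_\Z$ is finite. Two earlier lines of work each supply a part of this conclusion.

\emph{AR-maps with infinite-dimensional domain}. A compactum is \emph{cell-like} if, when embedded in an ANR, it contracts to a point in each of its neighborhoods. A surjection is cell-like if its point inverses are, so every AR-map is cell-like. Taylor \cite{taylor} constructed a cell-like map that is not a shape equivalence. Van Mill \cite{vanmill} then answered Borsuk's question in the negative, with a map from the Hilbert cube $Q$ onto a non-AR whose point inverses are Hilbert cubes. Kozlowski, van Mill, and Walsh \cite{kmw} gave a second way to obtain AR-maps from cell-like maps. They proved that if some cell-like map raises dimension, then there is a map from $Q$ onto a non-AR whose point inverses are points and cells of one fixed finite dimension. Theirs is the closest result to ours that we know. Daverman and Walsh \cite{daw} gave further examples of cell-like maps that are not shape equivalences, and Dijkstra, van Mill, and Mogilski \cite{dmm} showed that an AR-map can destroy strong countable-dimensionality. In all of these examples the domain is already infinite-dimensional.

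\emph{Cell-like maps that raise dimension}. By the resolution theorem of Edwards and Walsh \cite{walsh}, every compactum $Y$ with $\dim_\Z Y \leq n$ is the cell-like image of a compactum of dimension at most $n$. Dranishnikov \cite{dran} constructed an infinite-dimensional compactum with $\dim_\Z Y = 3$, and Dydak and Walsh \cite{dyw} constructed one with $\dim_\Z Y = 2$. So cell-like maps can raise dimension. But the point inverses in the resolution theorem, and in refinements such as \cite{levin}, arise as inverse limits of skeleta under null-homotopic bonding maps. That description gives no local contractibility, or even local connectedness.

\emph{The new step}. We begin with a cell-like map onto $Y$ and with the identity map of $Y$, and we enlarge the point inverses of the identity map infinitely many times. Each enlargement solves one extension problem for maps to a fixed sphere. The pieces that we insert are ARs manufactured from the point inverses of the given cell-like map, an idea that goes back to \cite{vanmill,kmw}. The danger is that every insertion adds to the dimension of the point inverses. We avoid it by perturbing a partition of unity on $Y$ by very small linear functions of the fiber coordinates. After this perturbation, each fiber needs repair at only finitely many points, and replacing finitely many points by ARs of bounded dimension can be repeated forever without increasing the bound.

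\emph{Standard facts}. Besides the theorems of Edwards--Walsh and Dydak--Walsh just quoted, we use the following.

\begin{enumerate}
\item[(A)] \emph{Retracts} \cite{borsuk}. A finite-dimensional compactum is an ANR if and only if it is locally $k$-connected for every $k$. A nonempty compact ANR is an AR if and only if every map of a sphere into it is null-homotopic. Being an ANR is a local property, and it passes to open subsets and to retracts. A union of two closed ANRs that meet in a point is an ANR. Crushing a compact ANR inside a compact ANR to a point yields an ANR.

\item[(B)] \emph{Cell-like maps} \cite{lacher,dav}. Let $r: F' \ra F$ be a cell-like map of compacta, with $F'$ an ANR. Let $(K,L)$ be a compact polyhedral pair, let $a: L \ra F'$ be a map, and let $b: K \ra F$ extend $ra$. Then $a$ extends to a map $b': K \ra F'$ with $rb'$ as close to $b$ as we wish. If $F'$ is an AR and $F$ is finite-dimensional, then $F$ is an AR.

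\item[(C)] \emph{Dimension} \cite{eng}. A compactum $X$ has $\dim X \leq m$ if and only if every map from a closed subset of $X$ to $S^m$ extends over $X$. In that case $X$ embeds in $\R^{2m+1}$, and every map from $X$ to a sphere of dimension greater than $m$ is null-homotopic. The bound $\dim \leq m$ passes to countable closed unions, to inverse limits of compacta, and to compacta that admit maps with arbitrarily small point inverses into compacta satisfying the bound. If a map of compacta $X \ra Z$ has point inverses of dimension at most $d$, then $\dim X \leq \dim Z + d$ (Hurewicz).

\item[(D)] \emph{Semialgebraic sets} \cite{bcr}. These are the finite Boolean combinations of sets defined by real polynomial inequalities, and a map is semialgebraic if its graph is. The class is closed under taking closures, and under images and preimages by semialgebraic maps. Compact semialgebraic sets can be triangulated, so they are ANRs.
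\end{enumerate}

\section{A Dimension-Raising AR-Map}

Fix a cell-like map $f: Z \ra Y$ of compacta with $\dim Z \leq n$, and put
\[
q = 2n+1, \qquad d = 2q+1 = 4n+3, \qquad m = d+n = 5n+3.
\]
It will be useful to have positive coordinates, so let $I = [1,2]$, and embed $Z$ in the cube $I^q$. A \emph{box} is a product of closed intervals. For a subset $P$ of a product, $P_y$ denotes its slice over the point $y$ of the first factor. Let
\[
G = \{(f(z),z) \mid z \in Z\} \subset Y \times I^q,
\]
so that $G_y = f^{-1}(y)$ is cell-like.

If $Y$ is infinite-dimensional, we cannot choose points near the sets $G_y$ continuously in $y$, since such choices would be maps $Y \ra I^q$ with small point inverses. Our first lemma says that if the choice may also depend on an auxiliary variable $x$, then for each $y$ it needs to fail at only finitely many $x$.

\begin{lemma}\label{lm:select}
Let $P$ be a neighborhood of $G$ in $Y \times I^q$, and let $B \subset \R^\ell$ be a box, $\ell \geq 1$. Then there are a closed set $C \subset Y \times B$ and a map $s: (Y \times B) - C \ra I^q$ such that for every $y \in Y$,
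\begin{enumerate}
\item $C_y$ is finite, and
\item $s(y,\cdot)$ is a semialgebraic map from $B - C_y$ into $P_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first make the usual partial choice over a skeleton of a nerve. Let $U(y,\epsilon)$ be the open $\epsilon$-neighborhood in $I^q$ of the union of the sets $G_{y'}$ with $\operatorname{dist}(y,y') < \epsilon$. For every $\epsilon > 0$ there is a $\delta > 0$ such that $U(y,\delta)$ contracts in $U(y,\epsilon)$ for all $y$. Indeed, since $G$ is closed and $G_{y_0}$ is cell-like, each $y_0$ has an $\eta < \epsilon$ such that $U(y_0,2\eta)$ contracts in the $\epsilon$-neighborhood of $G_{y_0}$. Then $\delta = \eta$ works for all $y$ within $\eta$ of $y_0$, and $Y$ is compact.

Choose $\epsilon_\ell > \dots > \epsilon_0 > 0$, in that order, so that for every $y$ we have $U(y,2\epsilon_\ell) \subset P_y$ and $U(y,2\epsilon_j)$ contracts in $U(y,\epsilon_{j+1})$. Cover $Y$ by nonempty open sets $V_1, \dots, V_k$ of diameter less than $\epsilon_0$, with repetitions if necessary so that $k > \ell$. Realize the nerve of this indexed cover in the standard simplex of $\R^k$. For each simplex $\tau$ of the nerve, pick a point $y_\tau$ in $V_\tau = \bigcap_{i \in \tau} V_i$.

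We define a map $\sigma$ from the $\ell$-skeleton of the nerve to $I^q$ with $\sigma(\tau) \subset U(y_\tau, \epsilon_{\dim \tau})$. A vertex $\tau$ goes to a point of $G_{y_\tau}$. If $\sigma$ has been defined on the $j$-skeleton and $\dim \tau = j+1$, then $\sigma(\partial\tau) \subset U(y_\tau, 2\epsilon_j)$, so $\sigma$ extends over $\tau$ as required. The conditions on $\sigma$ are open, so we may take $\sigma$ to be piecewise linear. We have
\begin{equation}\label{eq:carrier}
\sigma(\tau) \subset U(y,2\epsilon_\ell) \subset P_y \quad \text{for all } y \in V_\tau.
\end{equation}

Now comes the perturbation. Let $\{\kappa_i\}$ be a partition of unity subordinate to $\{V_i\}$. Choose $a_1, \dots, a_k \in \R^\ell$, any $\ell+1$ of them affinely independent, and so short that $\abs{a_i \cdot x} < \frac{1}{2k}$ for all $x \in B$. Put
\[
u_i(y,x) = \kappa_i(y) + a_i \cdot x.
\]
Let $\mu(y,x)$ be the $(\ell+1)$st largest of these $k$ numbers, counted with multiplicity, and put
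\[
\omega_i = \max\left\{0,\ u_i - \max\{\mu, \tfrac{1}{2k}\}\right\}, \qquad \omega = (\omega_1, \dots, \omega_k), \qquad C = \omega^{-1}(0).
\]
The map $\omega$ is continuous, and it is piecewise linear in $x$. At most $\ell$ of the $\omega_i$ are positive at any point. If $\omega_i(y,x) > 0$, then $u_i > \frac{1}{2k}$, so $\kappa_i(y) > 0$ and $y \in V_i$. Therefore
\[
s = \sigma\left(\frac{\omega}{\omega_1 + \dots + \omega_k}\right)
\]
is defined and continuous off $C$, and it satisfies (2) by \eqref{eq:carrier}.

Some $\kappa_i(y)$ is at least $\frac{1}{k}$, so the largest $u_i$ always exceeds $\frac{1}{2k}$. Hence at a point of $C$ the largest $u_i$ equals $\mu$, which means that $\ell+1$ of the $u_i$ are equal. For a given $y$ and a given set of $\ell+1$ indices, that is a nonsingular system of $\ell$ linear equations in $x$. So $C_y$ has at most $\binom{k}{\ell+1}$ points.
\end{proof}

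Next we describe the ARs that will be inserted at the points where the choice fails. Divide $I^q$ into closed dyadic cubes of side $2^{-j}$, and let $N^j_y$ be the union of those that meet $G_y$. It is a polyhedral neighborhood of $G_y$ in $I^q$. The set $N^j \subset Y \times I^q$ with these slices is closed, being the union of the sets $f(Z \cap \Delta) \times \Delta$ over the cubes $\Delta$. Also
\[
Y \times I^q = N^0 \supset N^1 \supset N^2 \supset \cdots \quad \text{and} \quad \bigcap_j N^j = G.
\]
So the \emph{telescope}
\[
T = (G \times \{0\}) \cup \bigcup_{j \geq 0} \left(N^j \times [2^{-j-1}, 2^{-j}]\right) \subset Y \times I^q \times [0,1]
\]
is compact. We will form cones in which $T_y$, with its two ends crushed, plays the role of the interval.

Such a cone need not be semialgebraic at its vertex, and later stages of the construction may have to operate at that very point. So we embed the cone with a vertex too sharp for any polynomial to resolve.

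\begin{defin}
(1) A compact set $H \subset \R^\ell$ is a \emph{horn} at a point $p \in H$ if every real polynomial has constant sign (positive, negative, or zero) on some punctured neighborhood of $p$ in $H$. We allow $H = \{p\}$. (2) A compact set $F \subset \R^\ell$ is \emph{almost semialgebraic} if every $p \in F$ has a neighborhood in $F$ of the form $S \cup H$, where $S$ is compact and semialgebraic, $H$ is a horn at $p$, and $S \cap H = \{p\}$, and if we can take $H = \{p\}$ for all but finitely many $p$.
\end{defin}

Notice that if $H$ is a horn at $p$, then every semialgebraic set either contains or misses some punctured neighborhood of $p$ in $H$. A horn in which $p$ is not isolated thus determines a point of the real spectrum \cite{bcr}. We obtain horns in the familiar way, by giving the variables rationally independent weights.

Fix positive numbers $\alpha_1, \dots, \alpha_{2q}$ and $\alpha_d = 1$ that are linearly independent over the rationals. For $i \leq 2q$, let $\lambda_i: [0,1] \ra [0,1]$ agree with $t^{\alpha_i}$ at $0$ and at the points $2^{-j}$, $j \geq 0$, and be linear on each interval $[2^{-j-1},2^{-j}]$. Then $\lambda_i(t)/t^{\alpha_i}$ lies between $2^{-\alpha_i}$ and $2^{\alpha_i}$ for $t>0$. Define $h: I^q \times I^q \times [0,1] \ra \R^d$ by
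\[
h(v,w,t) = \big(\lambda_1(t) v_1, \dots, \lambda_q(t) v_q,\ (1-t)\lambda_{q+1}(t) w_1, \dots, (1-t)\lambda_{2q}(t) w_q,\ t\big).
\]
Then $h(v,w,1) = (v,0,1)$ and $h(v,w,0) = 0$, and $h$ makes no other identifications. For $R \subset I^q$ and $y \in Y$, let
\[
J(R,y) = h(R \times T_y) \subset \R^d.
\]

\begin{lemma}\label{lm:cone}
If $R \subset I^q$ is a nonempty finite union of boxes, then $J(R,y)$ is an almost semialgebraic AR, and each of its points other than the origin has a semialgebraic neighborhood in it.
\end{lemma}

\begin{proof}
If $(w,t) \in T_y$ and $t \leq t' \leq 1$, then $(w,t') \in T_y$. So $T_y$ deforms onto $I^q \times \{1\}$ and is contractible. It is locally a polyhedron where $t > 0$. Given $w \in G_y$ and $j$, take a small box $\Delta \subset N^j_y$ that is a neighborhood of $w$ in $I^q$. Then the neighborhood $T_y \cap (\Delta \times [0,2^{-j}])$ of $(w,0)$ deforms within itself onto $\Delta \times \{2^{-j}\}$. So $T_y$ is locally contractible, and it is an AR by (A).

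Let $W$ be obtained from $T_y$ by crushing $G_y \times \{0\}$ to a point $w_0$ and $I^q \times \{1\}$ to another point. The map $(w,t) \mapsto (t(1-t)w,t)$ embeds $W$ in $\R^{q+1}$, so $W$ is an AR by (B). Now $h$ identifies $J(R,y)$ with $(R \times W)/(R \times \{w_0\})$. This space is an ANR by (A), and it is contractible because $W$ strongly deformation retracts to $w_0$. So it is an AR.

For each $j$, the part of $J(R,y)$ where $t \geq 2^{-j}$ is the image of a compact polyhedron under a semialgebraic map. It remains to see that $J(R,y)$ is a horn at the origin. Where $0 < t \leq \frac{1}{2}$, the $i$th coordinate lies between two fixed positive multiples of $t^{\alpha_i}$. So the monomial with exponents $e_1, \dots, e_d$ lies between two fixed positive multiples of $t^{e_1\alpha_1 + \dots + e_d\alpha_d}$, and different monomials give different powers of $t$. For small $t$, a nonzero polynomial therefore has the sign of the coefficient of its monomial with the lowest power.
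\end{proof}

The next lemma says that these cones can be inserted into a fiber without spoiling it.

\begin{lemma}\label{lm:insert}
Let $F \subset \R^\ell$ be an almost semialgebraic AR with $\dim F \leq d$, and let $C \subset F$ be finite. Let $s$ be a bounded, continuous, semialgebraic map to $\R^d$, defined on a semialgebraic set containing $F - C$. For each $c \in C$, let $J_c \subset \R^d$ be an almost semialgebraic AR. Suppose that every cluster value of $s(x)$, as $x \ra c$ in $F - C$, lies in $J_c$ and has a semialgebraic neighborhood in $J_c$. Then
\[
F' = \{(x,s(x)) \mid x \in F - C\} \cup \bigcup_{c \in C} (\{c\} \times J_c)
\]
is an almost semialgebraic AR with $\dim F' \leq d$.
\end{lemma}

\begin{proof}
The hypothesis on cluster values makes $F'$ compact. It is a countable union of compact sets, each of which embeds in $F$ or in $\R^d$, so $\dim F' \leq d$. Let $r: F' \ra F$ be the projection. We examine $F'$ near $r^{-1}(x)$ for each $x \in F$. Take a neighborhood $S \cup H$ of $x$ as in the definition. After intersecting it with a small closed ball, we may assume that it contains no point of $C$ except possibly $x$, and that either $H = \{x\}$ or $x$ is not isolated in $H$.

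Suppose $x \notin C$. Then $r$ is a homeomorphism over $S \cup H$, so $F'$ is an ANR near $r^{-1}(x)$. The graph of $s$ over $S$ is semialgebraic. The graph over $H$ is a horn, because for any polynomial $\rho$ the sets where $\rho(x',s(x'))$ is positive, negative, or zero are semialgebraic.

Suppose $x = c \in C$. The closure of the graph of $s$ over $S - \{c\}$ is compact and semialgebraic, and its points over $c$ come from cluster values. Its union with $\{c\} \times J_c$ is $r^{-1}(S)$. So if $v$ is a cluster value at $c$, then $(c,v)$ has a compact semialgebraic neighborhood in $r^{-1}(S)$. Near all other points of $r^{-1}(c)$, the set $r^{-1}(S)$ coincides with $\{c\} \times J_c$. If $H = \{c\}$, there is nothing more to check.

Otherwise, $s(x')$ has a limit $v$ as $x' \ra c$ in $H - \{c\}$. For if a number $a$ lay strictly between the lower and upper limits of a coordinate $s_i$, then the semialgebraic set $\{s_i > a\}$ would neither contain nor miss any punctured neighborhood of $c$ in $H$. Let $p = (c,v)$, and let $H'$ be the graph of $s$ over $H - \{c\}$ together with $p$. Then $r$ maps $H'$ homeomorphically onto $H$, and $H'$ is a horn at $p$ for the same reason as before. Moreover
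\[
r^{-1}(S \cup H) = r^{-1}(S) \cup H', \qquad r^{-1}(S) \cap H' = \{p\}.
\]
So $H'$ affects no point of $r^{-1}(c)$ other than $p$, and $p$ has a neighborhood $S' \cup H'$ of the required form. If $O \subset S \cup H$ is an open neighborhood of $c$ in $F$, then $O \cap H$ is a retract of $O$, by sending $O \cap S$ to $c$. So $O \cap H$ is an ANR, and near $p$ the space $F'$ is a union of two closed ANRs meeting in a point.

We conclude that $F'$ is an ANR. A horn is needed only over the finitely many points of $F - C$ that needed one, at the points $p$, and at the finitely many points of the sets $\{c\} \times J_c$ that needed one. So $F'$ is almost semialgebraic. Finally, $r$ is cell-like and $F$ is an AR, so by (B) every map of a sphere into $F'$ extends over the ball. Hence $F'$ is an AR.
\end{proof}

\begin{defin}
A \emph{family} is a compact set $E \subset Y \times \R^\ell$, for some $\ell \geq 1$, all of whose slices $E_y$ are almost semialgebraic ARs of dimension at most $d$. We write $\pi: E \ra Y$ for the projection.
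\end{defin}

For example, $Y \times \{0\} \subset Y \times \R$ is a family. The projection of any family is an AR-map, but the family itself may be infinite-dimensional. We can now remove that defect.

\begin{thm}\label{thm:main}
Let $Y$ be a compactum with $\dim_\Z Y \leq n$. Then there are a compactum $D$ and a surjective map $g: D \ra Y$ such that
\begin{enumerate}
\item $\dim D \leq 5n+3$, and
\item for every $y \in Y$, $g^{-1}(y)$ is an AR of dimension at most $4n+3$.
\end{enumerate}
\end{thm}

\begin{proof}
The Edwards--Walsh theorem provides a cell-like map $f: Z \ra Y$ with $\dim Z \leq n$, and we keep the notation above.

\emph{The plan}. The space $D$ will be an inverse limit of families, in which every map from a closed set to $S^m$ eventually extends. A map from a closed subset of a family $E$ extends once we pull $E$ back to $Z$, because the pullback is finite-dimensional. Lemma \ref{lm:select} brings that extension down to $E$, except at finitely many points of each slice. At those points we insert cones, and their telescopes carry the rest of the extension.

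\emph{Solving one extension problem}. Here is the step that we will repeat.

\begin{lemma}\label{lm:step}
Let $E \subset Y \times \R^\ell$ be a family, let $A \subset E$ be closed, and let $\phi: A \ra S^m$ be a map. Then there is a family $E' \subset E \times \R^d \subset Y \times \R^{\ell+d}$ such that the projection $r: E' \ra E$ is an AR-map and $\phi r: r^{-1}(A) \ra S^m$ extends over $E'$.
\end{lemma}

\begin{proof}
Extend $\phi$ over a closed neighborhood $A_1$ of $A$. The pullback
\[
\widehat{E} = \{(e,z) \in E \times I^q \mid z \in G_{\pi(e)}\}
\]
maps to $Z$ with point inverses $E_{f(z)}$, so $\dim \widehat{E} \leq n+d = m$ by (C). Therefore the map $(e,v) \mapsto \phi(e)$ on $A_1 \times I^q$ extends over $(A_1 \times I^q) \cup \widehat{E}$, and then to a map $\Phi: \Omega \ra S^m$ on an open neighborhood $\Omega$ of that set in $E \times I^q$. The image under $\pi \times \mathrm{id}$ of the complement of $\Omega$ is a compact set that misses $G$. Choose a neighborhood $P$ of $G$ that misses this compact set and is a finite union of products of closed subsets of $Y$ with boxes. Then
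\[
R = (A_1 \times I^q) \cup \{(e,v) \in E \times I^q \mid v \in P_{\pi(e)}\}
\]
is a compact subset of $\Omega$, and each slice $R_e$ is a nonempty finite union of boxes.

Apply Lemma \ref{lm:select} to $P$ and a box $B$ with $E \subset Y \times B$, and from now on write $C$ for the part of the resulting closed set that lies in $E$. Then $(e,s(e)) \in R$ for all $e \in E - C$. Let $C_1 = C - \Int A_1$, a closed set that misses $A$. For $c \in C$ put
\[
J_c = \begin{cases} J(R_c,\pi(c)) & \text{if } c \in C_1, \\ I^q \times \{0\} \times \{1\} & \text{if } c \in C - C_1. \end{cases}
\]
In both cases, the part of $J_c$ with last coordinate $1$ is $R_c \times \{0\} \times \{1\}$. Define
\[
E' = \{(e,s(e),0,1) \mid e \in E - C\} \cup \bigcup_{c \in C} (\{c\} \times J_c).
\]
This set is the union of
\[
E^\flat = \{(e,v,0,1) \mid (e,v) \in R, \text{ and either } e \in C \text{ or } v = s(e)\}
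\]
and the image $E^\sharp$ of
\[
L = \{(c,v,w,t) \mid c \in C_1,\ v \in R_c,\ (w,t) \in T_{\pi(c)}\}
\]
under $\mathrm{id} \times h$. Both $E^\flat$ and $L$ are compact, so $E'$ is compact. The point inverses of $r$ are points and the ARs $J_c$. Since $R$ is closed, the cluster values of $(s,0,1)$ at $c$ lie in $R_c \times \{0\} \times \{1\}$. So Lemmas \ref{lm:cone} and \ref{lm:insert} apply to each slice, and $E'$ is a family.

We define the extension on $E^\flat$ to be $\Phi(e,v)$. Since $r^{-1}(A) \subset E^\flat$, this does extend $\phi r$. To continue it over $E^\sharp$, consider the decreasing sequence of compacta
\[
K^j = \{(c,v,w) \mid c \in C_1,\ v \in R_c,\ w \in N^j_{\pi(c)}\}.
\]
Their intersection $K$ maps to $Z$ by $(c,v,w) \mapsto w$. Each slice of $C_1$ is finite, so each point inverse lies in a finite union of $q$-cubes. Hence $\dim K \leq n+q < m$, and the map $(c,v,w) \mapsto \Phi(c,v)$ is homotopic on $K$ to a constant $b \in S^m$. That homotopy, together with the two maps at its ends, is a map
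\[
(K \times [0,1]) \cup (K^0 \times \{0,1\}) \ra S^m.
\]
It extends to a neighborhood in $K^0 \times [0,1]$, and the neighborhood contains $K^j \times [0,1]$ for some $j$. Fix this $j$.

Now define $\Psi: L \ra S^m$ to be $\Phi(c,v)$ where $t \geq 2^{-j}$, to be $b$ where $t \leq 2^{-j-1}$, and to follow the homotopy on $K^j \times [2^{-j-1},2^{-j}]$. These three closed sets cover $L$, and the definitions agree where they meet. At $t = 1$ the map $\Psi$ does not depend on $w$, and at $t = 0$ it is constant. So $\Psi$ descends to a continuous map on $E^\sharp$. It equals $\Phi(c,v)$ on $E^\sharp \cap E^\flat$, where $t = 1$, and this completes the extension.
\end{proof}

\emph{Solving all of them}. We build families $E_0 \leftarrow E_1 \leftarrow E_2 \leftarrow \cdots$, starting with $E_0 = Y \times \{0\}$. As soon as $E_k$ has been built, choose a countable dense set of maps $\psi: E_k \ra \R^{m+1}$. Each chosen $\psi$ poses an extension problem, namely the map $\psi/\abs{\psi}$ on the closed set $\{\abs{\psi} \geq \frac{1}{2}\}$. Schedule the problems so that every problem posed on $E_k$ is taken up at some stage $j \geq k$, one problem at each stage. At stage $j$, pull the scheduled problem back to $E_j$ and let $E_{j+1}$ be given by Lemma \ref{lm:step}. Let $D$ be the inverse limit, with projections $r_k: D \ra E_k$, and let $g = \pi r_0$. The bonding maps are onto, so $g$ is onto.

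Let $A \subset D$ be closed and let $\phi: A \ra S^m$ be a map. Extend $\phi$ to $\bar\phi: D \ra \R^{m+1}$. By the Stone--Weierstrass theorem there are a $k$ and a chosen map $\psi$ on $E_k$ with $\abs{\psi r_k - \bar\phi} < \frac{1}{2}$. On $A$ we then have $\abs{\psi r_k} > \frac{1}{2}$, and $\phi$ is homotopic to $\psi r_k/\abs{\psi r_k}$. The latter map extends over $D$ by construction. By the homotopy extension theorem, so does $\phi$. Hence $\dim D \leq m$, which is (1).

\emph{The point inverses in the limit}. Fix $y$. Then $F = g^{-1}(y)$ is the inverse limit of the ARs $F_k = (E_k)_y$, so $\dim F \leq d$. Write $r^j_i: F_j \ra F_i$ for the bonding maps; each $r^{j+1}_j$ is cell-like.

Let $O \subset F_k$ be open, and let $a: S^p \ra F$ be a map such that $r_k a$ extends to a map $b_k: B^{p+1} \ra O$ of the ball. We claim that $a$ is null-homotopic in $r_k^{-1}(O)$. Given $\epsilon > 0$, use (B) for $j = k, k+1, \dots$ to find $b_{j+1}: B^{p+1} \ra F_{j+1}$ that extends $r_{j+1}a$ and satisfies
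\[
\operatorname{dist}\big(r^{j+1}_i b_{j+1},\ r^j_i b_j\big) < 2^{-j}\epsilon \quad \text{for all } i \leq j.
\]
For each $i$, the maps $r^j_i b_j$ converge uniformly as $j \ra \infty$. Their limits are the coordinates of a map $B^{p+1} \ra F$ that extends $a$. Its $k$th coordinate is within $2\epsilon$ of $b_k$, so it takes values in $O$ when $\epsilon$ is small. This proves the claim.

The sets $r_k^{-1}(O)$ form a basis for $F$, and each $F_k$ is locally contractible. So the claim shows that $F$ is locally $p$-connected for every $p$. With $O = F_0$, which is a point, it shows that every map of a sphere into $F$ is null-homotopic. By (A), $F$ is an AR, which is (2).
\end{proof}

By the Vietoris--Begle theorem, an AR-map cannot raise $\dim_\Z$, and $\dim_\Z \leq \dim$ for every compactum. So Theorem \ref{thm:main} gives the characterization promised in the introduction. It also settles Borsuk's question in finite dimensions.

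\begin{cor}
Every compact manifold $M$ of dimension at least $27$, with or without boundary, has an upper semicontinuous decomposition into compact ARs of dimension at most $11$ whose quotient is infinite-dimensional and is not an ANR.
\end{cor}

\begin{proof}
Let $Y$ be the infinite-dimensional compactum of Dydak and Walsh, with $\dim_\Z Y = 2$. Theorem \ref{thm:main} gives an AR-map $g: D \ra Y$ with $\dim D \leq 13$ and point inverses of dimension at most $11$. Embed $D$ in a coordinate ball of $M$, and decompose $M$ into the sets $g^{-1}(y)$ and the points of $M - D$. The equivalence relation is closed, so the decomposition is upper semicontinuous and its quotient $X$ is a compactum. Since $X$ contains $Y$, it is infinite-dimensional.

Suppose $X$ were an ANR. Then for every $\epsilon > 0$ there would be a compact polyhedron $K$ and maps $X \ra K \ra X$ whose composition is within $\epsilon$ of the identity. By (B), the second map lifts to $M$ with error less than $\epsilon$. The resulting map $X \ra M$ has point inverses of diameter at most $4\epsilon$. By (C) we would have $\dim X \leq \dim M$, a contradiction.
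\end{proof}

\section{Conclusion and Questions}

Requiring the point inverses of a cell-like map to be locally contractible places no new restriction on the images of finite-dimensional compacta. Our construction does not determine how much more can be required of the point inverses, or how small the domain can be.

\begin{ques}
Can a map raise the dimension of a finite-dimensional compactum if all of its point inverses are cells, or are homeomorphic to contractible polyhedra? Our point inverses are inverse limits in which points are replaced by cones infinitely often, and we have no reason to think that they are polyhedra. The cells of \cite{kmw} suggest that cells might suffice, but we do not know how to carry out Lemma \ref{lm:step} while keeping the slices manifolds.
\end{ques}

\begin{ques}
What is the least dimension of a manifold on which an AR-map can raise dimension? By a theorem of Kozlowski and Walsh \cite{kw}, no cell-like map on a $3$-manifold raises dimension, so the answer lies between $4$ and $27$. We have not tried to optimize the upper bound. In the same spirit, can the bound $5n+3$ in Theorem \ref{thm:main} be lowered to $n$, as in the Edwards--Walsh theorem?
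\end{ques}

\begin{thebibliography}{DMM92}

\bibitem[BCR98]{bcr} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, Berlin, 1998.

\bibitem[Bor67]{borsuk} K. Borsuk, \emph{Theory of retracts}, Monografie Matematyczne 44, PWN, Warsaw, 1967.

\bibitem[Dav86]{dav} R. J. Daverman, \emph{Decompositions of manifolds}, Academic Press, Orlando, 1986.

\bibitem[DaW83]{daw} R. J. Daverman and J. J. Walsh, \emph{Examples of cell-like maps that are not shape equivalences}, Michigan Math. J. \textbf{30} (1983), 17--30.

\bibitem[DMM92]{dmm} J. J. Dijkstra, J. van Mill, and J. Mogilski, \emph{An AR-map whose range is more infinite-dimensional than its domain}, Proc. Amer. Math. Soc. \textbf{114} (1992), 279--285.

\bibitem[Dra88]{dran} A. N. Dranishnikov, \emph{On a problem of P. S. Aleksandrov}, Mat. Sb. \textbf{135} (1988), 551--557.

\bibitem[DyW93]{dyw} J. Dydak and J. J. Walsh, \emph{Infinite-dimensional compacta having cohomological dimension two: an application of the Sullivan conjecture}, Topology \textbf{32} (1993), 93--104.

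\bibitem[Eng78]{eng} R. Engelking, \emph{Dimension theory}, North-Holland, Amsterdam, 1978.

\bibitem[KMW81]{kmw} G. Kozlowski, J. van Mill, and J. J. Walsh, \emph{AR-maps obtained from cell-like maps}, Proc. Amer. Math. Soc. \textbf{82} (1981), 299--302.

\bibitem[KW83]{kw} G. Kozlowski and J. J. Walsh, \emph{Cell-like mappings on $3$-manifolds}, Topology \textbf{22} (1983), 147--151.

\bibitem[Lac77]{lacher} R. C. Lacher, \emph{Cell-like mappings and their generalizations}, Bull. Amer. Math. Soc. \textbf{83} (1977), 495--552.

\bibitem[Lev03]{levin} M. Levin, \emph{Cell-like resolutions preserving cohomological dimensions}, Algebr. Geom. Topol. \textbf{3} (2003), 1277--1289.

\bibitem[Mil81]{vanmill} J. van Mill, \emph{A counterexample in ANR theory}, Topology Appl. \textbf{12} (1981), 315--320.

\bibitem[Sma57]{smale} S. Smale, \emph{A Vietoris mapping theorem for homotopy}, Proc. Amer. Math. Soc. \textbf{8} (1957), 604--610.

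\bibitem[Tay75]{taylor} J. L. Taylor, \emph{A counterexample in shape theory}, Bull. Amer. Math. Soc. \textbf{81} (1975), 629--632.

\bibitem[Wal81]{walsh} J. J. Walsh, \emph{Dimension, cohomological dimension, and cell-like mappings}, Shape Theory and Geometric Topology, Lecture Notes in Math. 870, Springer, Berlin, 1981, 105--118.

\end{thebibliography}

\end{document}
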